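# Symmetric Powers, Hidden Sheaves and a Solution of the Russell–Shparlinski Problem

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $k$ be a finite field of odd order $q$, and let $f\in k[X]$ be an unknown monic square-free polynomial of degree $d$. A black box, which may be queried in superposition, returns the Legendre symbol of $f(x)$ for $x\in k$. For $d=1$ a quantum computer finds $f$ quickly. For general $d$, Russell and Shparlinski showed that $O(d)$ queries suffice, but their method is not efficient.

**Problem.** For fixed $d$, can $f$ be found in quantum time polynomial in $\log q$?

We show that it can. More generally, we give a polynomial-time quantum algorithm that finds the conductor of any irreducible $\ell$-adic sheaf of bounded complexity on the line, from any function correlated with its trace function. The proof replaces the data of the black box by the trace function of a symmetric power of the sheaf, which has a period that the data do not show.

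## Introduction

### The Legendre sequence

Damgård [Da] proposed the Legendre symbols $\left(\frac{x+s}{p}\right)$, with a secret shift $s$, as a source of pseudorandom bits. Van Dam, Hallgren and Ip [DHI] showed that superposition queries reveal $s$ in polynomial time. Their algorithm uses the fact that a shift becomes a phase after a Fourier transform.

### The hidden polynomial problem

The natural way to defeat this attack is to replace $x+s$ by a polynomial $f(x)$ of higher degree. Russell and Shparlinski [RS] studied the resulting problem. They gave a classical algorithm of complexity $O(d^2p^{d+\varepsilon})$ and proved that the quantum query complexity is $O(d)$. Ivanyos, Karpinski, Santha, Saxena and Shparlinski [IKSSS] treated oracles for powers of $f(x)$. The same function is studied in cryptography as the higher-degree Legendre pseudorandom function [Kh, BBUV]; see [FS] for quantum attacks on Legendre pseudorandom functions.

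To our knowledge, for every $d\ge2$ all previous algorithms for the Legendre oracle, classical or quantum, need time $p^{\Omega(1)}$.

### Geometric approach (symmetric powers)

Following Gurevich and Hadani [G, GH], we recognize a function on a finite set as the trace function of a sheaf. In their work, the sheaf does not distinguish a split torus from a non-split one, so an explicit formula in the split case controls the other case as well. Deligne's theory of weights then supplies the estimates.

Our algorithm involves a loosely analogous passage from split to non-split forms. With $D$ queries one can evaluate
$$t(x_1)\cdots t(x_D),$$
where $t$ is the hidden trace function. This is a function of the polynomial $h=\prod(X-x_i)$. It is defined only when the algebra $k[X]/h$ is split. However, it is the restriction of the trace function $\Lambda$ of a sheaf on the variety of *all* polynomials of degree $D$. Two facts about $\Lambda$ drive the proof.

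- The split polynomials carry about $1/D!$ of its mass. So a quantum computer can prepare a state with constant overlap with $\Lambda$, although it cannot evaluate $\Lambda$.
- In rank one, $\Lambda$ is periodic modulo the conductor. In rank $r$, it becomes periodic after $r-1$ Fourier transforms.

One more Fourier transform then reveals the period.

### Side remarks

**Remark 1: Sources of the ingredients.** Periodicity in rank one is the reciprocity law, as in Deligne's treatment of geometric class field theory. The tower of Fourier transforms is the expansion of Piatetski-Shapiro and Shalika, in the form given by Drinfeld and Laumon [Dr, Lau, FGKV]. A passage from points to symmetric functions, at a factorial cost, occurs in the interpolation algorithm of [CDHS]. Periodicity of the Jacobi symbol is used for factoring in [LPDS, KRVV]. What is new here is the use of these constructions to recover a hidden sheaf.

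**Remark 2: Limitations.** We need superposition queries, and we make no claim about classical queries. The dependence on $d$ is factorial, and we do not know whether it can be made polynomial. In higher rank we recover the conductor, not the whole sheaf.

### Results

1. **The Russell–Shparlinski problem.** For $q\ge16d^2$, the polynomial $f$ can be found in time $\sqrt{(2d)!}\,(d\log q)^{O(1)}$ (Theorem 2.1). This is polynomial in $\log q$ for fixed $d$, and even for $d=O(\log\log q/\log\log\log q)$. The same holds for all power residue symbols.

2. **The hidden sheaf problem.** The conductor of a sheaf of bounded rank and conductor degree can be found, with probability bounded below, from boundedly many copies of any state correlated with its trace function (Theorem 3.1). The proof uses Lafforgue's theorem.

3. **Consequences.** One-bit oracles give a bounded list containing the discriminant of a hidden doubly transitive cover, or the conductor of a hidden elliptic surface (Corollary 3.5). No function correlated with a sheaf as above is pseudorandom against quantum queries (Corollary 3.6).

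### Structure of the paper

Chapter 1 describes the model. Chapter 2 solves the hidden polynomial problem by an elementary argument. Chapter 3 treats all ranks, reducing the problem to a Geometrization Theorem and a Vanishing Lemma. The Appendix proves the Geometrization Theorem and constructs the circuits.

## Chapter 1. The Model

### 1.1 Trace functions

Let $k=\mathbb F_q$ and $\mathbb P=\mathbb P^1_k$. Fix a non-trivial character $\psi$ of $k$ and an identification $\overline{\mathbb Q}_\ell\simeq\mathbb C$.

**Definition 1.1.** A *sheaf of type* $(r,n)$ is a geometrically irreducible lisse sheaf $\mathcal F$ of rank $r$ on a dense open subset of $\mathbb P$, pure of weight $0$, whose conductor
$$N=N(\mathcal F)=\sum_x\big(r-\dim\mathcal F^{I_x}+\mathrm{Swan}_x\mathcal F\big)[x]$$
is non-zero and has degree at most $n$.

For a closed point $x$, let $\alpha_x$ be the multiset of eigenvalues of Frobenius on the inertia invariants $\mathcal F^{I_x}$. They have modulus $1$ outside $N$, and modulus at most $1$ on $N$ [De, §1.8]. Their power sums define the trace function $t_{\mathcal F}$ on each $\mathbb P(\mathbb F_{q^m})$, and $|t_{\mathcal F}|\le r$.

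Implied constants in statements about sheaves depend only on $r$ and $n$.

**Lemma 1.2 (Weights).** We have
$$S_m:=\sum_{x\in\mathbb P(\mathbb F_{q^m})}|t_{\mathcal F}(x)|^2=q^m+O(q^{m/2}).$$

*Proof.* On the affine curve $\mathbb P\smallsetminus N$ we have $\mathcal F\otimes\mathcal F^\vee=\overline{\mathbb Q}_\ell\oplus\mathcal G$. By geometric irreducibility, $H^1_c$ is the only non-zero compactly supported cohomology group of $\mathcal G$. Its dimension is $O(1)$ by the Grothendieck–Ogg–Shafarevich formula, and its weights are at most $1$ by [De, 3.3.1]. The points of $N$ contribute $O(1)$. ∎

### 1.2 Quantum circuits

The field $k$ is given by an explicit basis over its prime field. An oracle for a function $b$ is the unitary $|x,y\rangle\mapsto|x,y+b(x)\rangle$.

The following operations can be performed to precision $\eta$ in time polynomial in $\log q$ and $\log(1/\eta)$:

- Fourier transforms over $k$, and over cyclic groups of order $q^{O(1)}$ [Ki, DHI];
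- discrete logarithms in $k^*$ [Sho].

We analyze exact circuits and choose the precision at the end.

### 1.3 Split divisors

An effective divisor of degree $D$ is *split* if it is a sum of $D$ distinct points of $k\subset\mathbb P(k)$. We identify such a divisor with its monic polynomial. For a unit vector $u\in\ell^2(k)$ put
$$u^{(D)}(h)=\sqrt{D!}\;u(x_1)\cdots u(x_D)\qquad\text{if } h=\prod_i(X-x_i)\text{ is split},$$
and $u^{(D)}(h)=0$ for all other divisors. Then $\|u^{(D)}\|\le1$.

**Lemma 1.3.** A circuit of size $(D\log q)^{O(1)}$ maps $u^{\otimes D}$ to $u^{(D)}$ plus an orthogonal component flagged as failure.

*Proof.* Flag the tuples with a repeated entry. Replace every other tuple by its sorted version and the sorting permutation. Since $u^{\otimes D}$ is symmetric, the permutation register is in the uniform superposition and can be erased.

Next compute the coefficients of $h$, and erase the sorted tuple by computing the roots of $h$. Root finding takes randomized polynomial time [GG, Ch. 14]. Reduce its failure probability to $\eta q^{-D}$ and fix its coins in advance. With probability at least $1-\eta$, these coins work for all $h$ at once. ∎

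## Chapter 2. The Hidden Polynomial Problem

### 2.1 Formulation

**Theorem 2.1 (Hidden polynomial).** Let $w>1$ divide $q-1$, and suppose that $q\ge16d^2$. Given an oracle for
$$x\longmapsto f(x)^{(q-1)/w},$$
where $f$ is monic and square-free of degree $d$, a quantum algorithm finds $f$ with probability at least $2/3$ in time $\sqrt{(2d)!}\,(d\log q)^{O(1)}$.

The case $w=2$ is the problem of Russell and Shparlinski.

### 2.2 Proof of Theorem 2.1

**Step 1. Preparation.** Let $\chi$ be a character of $k^*$ of order $w$, with $\chi(0)=0$. The oracle value determines $\chi(f(x))$, through a discrete logarithm if necessary. So two queries prepare a unit vector $u$ with
$$u(x)=q^{-1/2}\chi(f(x))\qquad\text{whenever } f(x)\ne0.$$
Put $D=2d$ and prepare $u^{(D)}$ by Lemma 1.3.

**Step 2. Geometrization.** For *every* monic $h$ of degree $D$ define
$$\Lambda(h)=\chi\Big(\prod_{h(\beta)=0}f(\beta)\Big),$$
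where the product runs over the roots in $\bar k$, with multiplicity. This is the trace function of the $D$-th symmetric power of the Kummer sheaf $\mathcal L_{\chi(f)}$. Clearly $\|\Lambda\|\le q^{D/2}$.

There are at least $\binom{q-d}{D}$ split $h$ prime to $f$. On each of them $u^{(D)}(h)=\sqrt{D!}\,q^{-D/2}\Lambda(h)$. On all other $h$, one of the two functions vanishes. Therefore
$$\frac{\langle u^{(D)},\Lambda\rangle}{\|\Lambda\|}\ \ge\ \frac{\sqrt{D!}}{q^D}\binom{q-d}{D}\ \ge\ \frac{1-6d^2/q}{\sqrt{D!}}\ \ge\ \frac{5}{8\sqrt{D!}}. \tag{2.1}$$

Let $A=k[X]/f$. Since $D$ is even, the symmetry of the resultant gives
$$\Lambda(h)=\chi\big(\mathrm{Nm}_{A/k}(h\bmod f)\big). \tag{2.2}$$

**Step 3. Vanishing.** Write $h=X^D+g$, with $g$ in the space $V$ of polynomials of degree less than $D$. For $\xi\in V^*$ put
$$\widehat\Lambda(\xi)=q^{-D/2}\sum_{g\in V}\Lambda(X^D+g)\,\psi(\xi(g)).$$

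**Lemma 2.2 (Vanishing Lemma in rank one).** If $\widehat\Lambda(\xi)\neq0$, then $\xi(1),\xi(X),\dots,\xi(X^{D-1})$ are the first $2d$ terms of a linear recurrent sequence with minimal polynomial $f$.

*Proof.* By (2.2), the function $g\mapsto\Lambda(X^D+g)$ factors through the surjection $V\to A$. So $\xi$ factors through $A$.

Write $A$ as a product of fields $A_i$. Then $\widehat\Lambda(\xi)$ is a multiple of
$$\prod_i\ \sum_{a\in A_i}\chi(\mathrm{Nm}_{A_i/k}\,a)\,\psi(\xi(a)).$$
The norm maps are onto, so each character $\chi\circ\mathrm{Nm}_{A_i/k}$ is non-trivial. Hence $\xi$ is non-zero on every $A_i$, and it vanishes on no non-zero ideal of $A$. This says that the sequence $\xi(X^i\bmod f)$, $i\geq0$, has minimal polynomial $f$. ∎

Apply the Fourier transform on $V$ to $u^{(D)}$, measure $\xi$, and run the Berlekamp–Massey algorithm [GG, §12.3]. By Parseval's identity and (2.1), $\xi$ lies in the support of $\widehat\Lambda$ with probability at least $1/(3D!)$. In that case the output is $f$.

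**Step 4. Amplification.** Let $g\ne f$ be monic and square-free of degree $d$. Weil's bound gives
$$\Big|\sum_x\chi(f(x))\overline{\chi(g(x))}\Big|\le(2d-1)\sqrt q.$$
So the oracles of $f$ and $g$ agree on a proportion at most $\frac12+d/\sqrt q\le\frac34$ of $k$.

Query $O(d\log q)$ random points in advance. With probability at least $0.99$, the answers exclude all the fewer than $q^d$ wrong candidates. This gives a deterministic test for the output of Step 3. Amplitude amplification [BHMT] now finds $f$ with $O(\sqrt{D!})$ iterations. Precision $(D!\,q)^{-O(1)}$ suffices throughout. ∎

## Chapter 3. The Hidden Sheaf Problem

### 3.1 Formulation

Fix $r,n\ge1$, and put
$$D=r(r+1)n+1.$$

**Theorem 3.1 (Hidden sheaf).** There is a quantum algorithm, running in time $(\log q)^{O(1)}$, which receives $D$ copies of a unit vector $u\in\ell^2(k)$ and outputs a divisor or the symbol $\bot$. It has the following properties.

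1. For every sheaf $\mathcal F$ of type $(r,n)$, the output is $N(\mathcal F)$ with probability at least
$$\frac{|\kappa|^{2D}}{D!}-O(q^{-1/2}),\qquad\text{where}\quad\kappa=q^{-1/2}\sum_{x\in k}u(x)\overline{t_{\mathcal F}(x)}.$$
2. If $u=q^{-1/2}b$, with $b:k\to\{\pm1\}$ uniformly random, the output is $\bot$ with probability $1-O(1/q)$.

### 3.2 Preparation stage: the Fourier tower

Every vector bundle on $\mathbb P$ has the form $E=\bigoplus_i\mathcal O(a_i)$. We call the $a_i$ its *degrees*. A section of $E$ is a tuple of binary forms of these degrees.

For $1\le j\le r$ put $d_j=D+j(j-1)$. Consider pairs $(E,s)$, where $E$ has rank $j$, non-negative degrees and total degree $d_j$, and $s\in H^0(E)$. Let $\mathcal H_j$ be the space of functions on isomorphism classes of such pairs, with the norm
$$\|f\|^2=\sum_E\frac1{|\mathrm{Aut}\,E|}\sum_{s\in H^0(E)}|f(E,s)|^2. \tag{3.1}$$
Only $O(1)$ bundles occur. For $j=1$, the classes with $s\ne0$ are the effective divisors of degree $D$, and each has weight $1$ in (3.1). In particular $u^{(D)}\in\mathcal H_1$.

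For $\xi\in H^0(E)^*$ define
$$\widehat f(E,\xi)=|H^0(E)|^{-1/2}\sum_sf(E,s)\,\psi(\xi(s)).$$
By Serre duality, $H^0(E)^*=\mathrm{Ext}^1(E(2),\mathcal O)$. So $\xi$ defines an extension
$$0\longrightarrow\mathcal O\xrightarrow{\ s_\xi\ }E_\xi\longrightarrow E(2)\longrightarrow0.$$
The bundle $E_\xi$ has total degree $d_{j+1}$. Its degrees are non-negative, because $H^1(E_\xi(-1))=0$.

The pair $(E_\xi,s_\xi)$ determines $(E,\xi)$ up to isomorphism. The two pairs have the same automorphism group, because $\mathrm{Hom}(E(2),\mathcal O)=0$. We therefore obtain an isometry
$$T_j:\mathcal H_j\to\mathcal H_{j+1},\qquad (T_jf)(E_\xi,s_\xi)=\widehat f(E,\xi),$$
where $T_jf$ vanishes on all other pairs. Put $T=T_{r-1}\cdots T_1$.

**Lemma 3.2.** Each $T_j$ can be performed, to precision $q^{-O(1)}$, by a circuit of size $(\log q)^{O(1)}$.

The circuits are given in §A.2.

We say that a non-zero binary form $M$ *annihilates* $\xi\in H^0(E)^*$ if $\xi$ vanishes on $M\cdot H^0(E(-\deg M))$. For each degree, this is a linear condition on $M$.

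**The algorithm.**

1. Prepare $u^{(D)}$. Output $\bot$ if the failure flag is raised.
2. Apply $T$, apply the Fourier transform $f\mapsto\widehat f$, and measure $(E,\xi)$.
3. If all degrees of $E$ are at least $2n$, and $\xi$ has an annihilator of degree at most $n$, output the divisor of an annihilator of least degree. Otherwise output $\bot$.

### 3.3 Geometrization

Let $\mathcal F$ be a sheaf of type $(r,n)$ with conductor $N$. Write $s_\nu$ for the Schur polynomial of a partition $\nu$. The trace function of the $D$-th symmetric power of $\mathcal F$ is
$$\Lambda(h)=\prod_xs_{(n_x)}(\alpha_x),\qquad h=\sum_xn_x[x].$$
On split divisors it is given by
$$\Lambda(h)=t_{\mathcal F}(x_1)\cdots t_{\mathcal F}(x_D). \tag{3.2}$$

**Theorem 3.3 (Geometrization Theorem).** There is a function $\varphi\in\mathcal H_r$ with the following properties.

1. *(Function)* $T^*\varphi=\Lambda$.
2. *(Weight)* $\|\varphi\|^2=q^D\big(1+O(q^{-1/2})\big)$.
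3. *(Support)* $\varphi(E,s)=0$ unless all degrees of $E$ are at least $2n$.
4. *(Equivariance)* $\varphi(E,\cdot)$ is invariant under translation by $H^0(E(-N))$. For every point $x$ of $N$, its sum over each coset of $H^0(E(-N+[x]))$ is zero.

The proof is given in §A.1. The function $\varphi$ is the automorphic newform attached to $\mathcal F$. It is used only in the analysis, and the algorithm never evaluates it.

### 3.4 Geometric statement

**Lemma 3.4 (Vanishing Lemma).** If $\widehat\varphi(E,\xi)\ne0$, then the algorithm outputs $N$ on the outcome $(E,\xi)$.

*Proof.* We identify $N$ with a binary form. By property 3, all degrees of $E$ are at least $2n$. By property 4, the form $N$ annihilates $\xi$, and no proper divisor of $N$ does.

Let $M$ be an annihilator of degree at most $n$, and put $G=\gcd(M,N)$. Two coprime binary forms of degrees $a$ and $b$ generate all forms of degree at least $a+b-1$. Apply this to $M/G$ and $N/G$ in each summand of $E$. It shows that $G$ annihilates $\xi$. Hence $G=N$, that is, $N$ divides $M$. ∎

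### 3.5 Proof of Theorem 3.1

**Step 1. Reduction to an inner product.** By the Vanishing Lemma and the Cauchy–Schwarz inequality, the probability of the output $N$ is at least
$$\frac{|\langle Tu^{(D)},\varphi\rangle|^2}{\|\varphi\|^2}=\frac{|\langle u^{(D)},\Lambda\rangle|^2}{q^D(1+O(q^{-1/2}))}. \tag{3.3}$$
Here we used properties 1 and 2.

**Step 2. The split computation.** By (3.2),
$$\langle u^{(D)},\Lambda\rangle=\frac1{\sqrt{D!}}\sum_{x_1,\dots,x_D\text{ distinct}}\ \prod_iu(x_i)\overline{t_{\mathcal F}(x_i)}.$$
The tuples with a repeated entry would contribute at most
$$\binom D2\Big(\sum_x|u\,t_{\mathcal F}|^2\Big)\Big(\sum_x|u\,t_{\mathcal F}|\Big)^{D-2}=O(q^{(D-2)/2}).$$
Therefore
$$\langle u^{(D)},\Lambda\rangle=\frac{q^{D/2}}{\sqrt{D!}}\big(\kappa^D+O(1/q)\big).$$
Since $|\kappa|\le r$, this and (3.3) prove assertion 1.

**Step 3. Random functions.** For random signs, the expectation of $|u^{(D)}\rangle\langle u^{(D)}|$ is $D!\,q^{-D}$ times the projection onto the split divisors.

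We count the outcomes $(E,\xi)$ which do not give $\bot$. There are $O(1)$ bundles. Each such $\xi$ is annihilated by a form of degree exactly $n$. There are $O(q^n)$ such forms up to scalars, and each annihilates $q^{rn}$ functionals.

The probability of an output other than $\bot$ is therefore $O(q^{(r+1)n-D})=O(1/q)$. This proves assertion 2.

The running time follows from Lemmas 1.3 and 3.2, with total error $O(1/q)$. ∎

### 3.6 Consequences

**Corollary 3.5.** Let $\mathcal F$ be a sheaf of type $(r,n)$ with real trace function. Suppose that an oracle $b:k\to\{\pm1\}$ satisfies $b(x)t_{\mathcal F}(x)\ge0$ for all but $O(1)$ points $x$. Then, in quantum time $(\log q)^{O(1)}$, one can compute a list of $O(1)$ divisors which contains $N(\mathcal F)$ with probability at least $2/3$.

*Proof.* Take $u=q^{-1/2}b$. We have $|t_{\mathcal F}|\ge t_{\mathcal F}^2/r$, so Lemma 1.2 gives $\kappa\ge1/r-O(q^{-1/2})$. For large $q$, repeat the algorithm $O(1)$ times. For bounded $q$, list all effective divisors of degree at most $n$. ∎

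Here are two examples, in which all polynomials have bounded degree.

- **Hidden covers.** Let $P(X,Y)$ be separable in $Y$, with doubly transitive geometric Galois group. The oracle reports whether $P(x,Y)$ has a root in $k$. Take for $\mathcal F$ the permutation sheaf modulo the constants. Away from finitely many points, its trace is the number of roots minus one. Its conductor is the discriminant divisor of the cover. The Galois group may be non-abelian and simple, in which case the cover has no non-trivial geometrically abelian subcover.

- **Hidden elliptic surfaces.** Let $y^2=z^3+a(X)z+c(X)$ have non-constant $j$-invariant, in characteristic at least $5$. The oracle reports whether the fibre at $x$ has more than $q+1$ points. After a sign change, the corollary applies to the normalized first cohomology of the family. The list contains the conductor of the surface.

**Corollary 3.6.** Fix $\varepsilon>0$, and let $q$ be large in terms of $r,n,\varepsilon$. There is a polynomial-time quantum test, making a number of queries bounded in terms of $r,n,\varepsilon$, with the following properties.

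- It accepts a uniformly random $b:k\to\{\pm1\}$ with probability $O_\varepsilon(1/q)$.
- It accepts with probability at least $2/3$ every $b$ that satisfies $\big|\sum_xb(x)\overline{t_{\mathcal F}(x)}\big|\ge\varepsilon q$ for some $\mathcal F$ of type $(r,n)$.

*Proof.* Run the algorithm $O(\varepsilon^{-2D})$ times, and accept if some output is not $\bot$. ∎

## Appendix. Proofs for Chapter 3

### A.1 Proof of the Geometrization Theorem

Let $K=k(X)$, let $\mathbb A$ be its ring of adeles, and put $\mathbb O=\prod_x\mathcal O_x$. We use the character
$$\Psi(a)=\psi\Big(\sum_x\mathrm{Tr}\,\mathrm{Res}_x(a\,dX)\Big)$$
of $\mathbb A/K$. Fix an idele $\theta$ with divisor $2[\infty]$. Then $a\mapsto\Psi(\theta a)$ is unramified at every place.

Let $e_j=(0,\dots,0,1)\in K^j$. Let $K_1(N)\subset\mathrm{GL}_r(\mathbb O)$ be the group of matrices whose last row is congruent to $e_r$ modulo $N$.

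We rely on two known results.

**(L)** [La, Théorème VI.9; class field theory if $r=1$.] There is a unitary cuspidal representation $\pi$ of $\mathrm{GL}_r(\mathbb A)$ with the same local $L$- and $\varepsilon$-factors as $\mathcal F$ at every place. In particular, $\pi$ has conductor $N$. (One first twists $\mathcal F$ by a constant character to make its determinant of finite order. This twist is unitary, since $\mathcal F$ has weight $0$.)

**(N)** [JPSS, Shi, Ma.] The representation $\pi$ has a non-zero vector $\Phi$ fixed by $K_1(N)$, and none fixed by $K_1(N')$ for $N'<N$. Its local Whittaker functions, taken with respect to unramified characters, satisfy $W_x(1)\neq0$ and
$$W_x\big(\mathrm{diag}(\varpi^{\nu_1},\dots,\varpi^{\nu_{r-1}},1)\big)=\delta_B^{1/2}\,s_\nu(\alpha_x)\,W_x(1)$$
for every partition $\nu$ with at most $r-1$ parts. Here $\delta_B$ is the modulus character of the Borel subgroup, evaluated at the same diagonal matrix.

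**Step 1. Definition of $\varphi$.** For $g\in\mathrm{GL}_j(\mathbb A)$, let $E_g$ be the bundle whose local sections are the row vectors $w\in K^j$ with $wg$ integral. For an idele $z$ we have $E_{zg}=E_g(\mathrm{div}\,z)$.

For $j=r$, let $v_g\in E_g|_N$ be the element whose coordinates in the frame $g$ are $e_r$. The map $g\mapsto(E_g,v_g)$ identifies
$$\mathrm{GL}_r(K)\backslash\mathrm{GL}_r(\mathbb A)/K_1(N)$$
with the set of classes of pairs $(E,v)$ in which $v\in E|_N$ is non-zero at every point of $N$.

For $E$ of total degree $d_r$, put
$$\varphi(E,s)=\Phi(g)\qquad\text{if }(E,s|_N)\simeq(E_g,v_g).$$
Put $\varphi(E,s)=0$ if $s$ vanishes at a point of $N$.

**Step 2. Support.** Represent $(E,v)$ by $t\gamma$, where $\gamma\in\mathrm{GL}_r(\mathbb O)$ and $t$ is diagonal with increasing degrees $a_i=\deg\mathrm{div}\,t_i$.

Suppose that $a_{i+1}-a_i\ge\deg N-1$ for some $i$. For $b\le i<c$ we then have $H^1(\mathcal O(a_c-a_b)(-N))=0$. Equivalently,
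$$\mathbb A=K+(t_b/t_c)N\mathbb O.$$
The principal congruence subgroup of level $N$ is normal in $\mathrm{GL}_r(\mathbb O)$ and fixes $\Phi$. It follows that $\Phi(yt\gamma)=\Phi(t\gamma)$ for every $y$ in the adelic unipotent radical of type $(i,r-i)$. By cuspidality, $\Phi(t\gamma)=0$.

So on the support of $\varphi$ all gaps between consecutive degrees are less than $n$. The smallest degree is then at least
$$\frac{d_r}r-\frac{(r-1)n}2\ \ge\ (r+1)n-\frac{(r-1)n}2\ \ge\ 2n.$$
This proves property 3, and shows that $\varphi\in\mathcal H_r$.

**Step 3. Equivariance.** Translation invariance holds by definition.

Put $N'=N-[x]$. On the support of $\varphi$, the map $H^0(E)\to E|_N$ is onto. So a coset of $H^0(E(-N'))$ covers a fibre of $E|_N\to E|_{N'}$ uniformly. If this fibre contains vectors which are non-zero at every point of $N$, these vectors correspond to a single orbit $gK_1(N')/K_1(N)$.

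The sum of $\varphi$ over the coset is therefore a multiple of the average of $\Phi$ over $gK_1(N')$. That average is zero by (N). This proves property 4.

**Step 4. Descent.** In this step and the next we allow bundles with arbitrary degrees. Let $f$ be a finitely supported function on pairs of rank $j\ge2$ and fixed total degree, which vanishes when $s=0$. For an effective divisor $m$ define
$$(\mathcal D_mf)(E',s')=\operatorname*{avg}_{\xi\in\mathrm{Ext}^1(E'(2),\mathcal O)}f\big(E'_\xi(m),s_\xi\big)\,\overline{\psi(\xi(s'))}.$$
This function is again finitely supported. Here
$$\deg E'=\deg E-j\deg m-2(j-1), \tag{A.1}$$
where $E=E'_\xi(m)$.

A pair whose section has zero divisor $m$ is the same as a bundle $E'$ together with an extension of $E'(2)$ by $\mathcal O$. The automorphism group of such an extension is $\mathrm{Hom}(E'(2),\mathcal O)$. By Serre duality and Riemann–Roch,
$$\frac{|\mathrm{Ext}^1(E'(2),\mathcal O)|}{|\mathrm{Hom}(E'(2),\mathcal O)|}=q^{\deg E'+j-1}.$$
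Parseval's identity now gives, with the norm (3.1),
$$\|f\|^2=\sum_mq^{\deg E'+j-1}\,\|\mathcal D_mf\|^2. \tag{A.2}$$

Directly from the definitions, we also have
$$T_i^*=q^{(d_i+i)/2}\,\mathcal D_0 \tag{A.3}$$
on bundles with non-negative degrees.

**Step 5. Whittaker coefficients.** We express $\mathcal D_m$ adelically. For $g'\in\mathrm{GL}_{j-1}(\mathbb A)$ and a column $y\in\mathbb A^{j-1}$, put
$$p(y,g')=\begin{pmatrix}\theta g'&y\\0&1\end{pmatrix}.$$
The bundle $E_{p(y,g')}$ is an extension of $E_{g'}(2[\infty])$ by $\mathcal Oe_j$. Its class is the image of $y$ in $\mathbb A^{j-1}/(K^{j-1}+\theta g'\mathbb O^{j-1})$.

The Serre pairing of this class with $s'\in H^0(E_{g'})$ is the sum of the residues of $(s'y)\,dX$. Its sign convention does not matter, because $(E',s')\simeq(E',-s')$. So, if $\mathrm{div}\,z=m$,
$$(\mathcal D_mf)(E_{g'},s')=\int_{K^{j-1}\backslash\mathbb A^{j-1}}f\big(E_{z\,p(y,g')},e_j\big)\,\overline{\Psi(s'y)}\,dy. \tag{A.4}$$

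Let $m_1,\dots,m_r$ be effective divisors, with $m_r$ prime to $N$. Choose ideles $z_j$ with these divisors, taking $z_r=1$ at the points of $N$. Then $\varphi(E_g,e_r)=\Phi(g)$ for every $g$ of the relevant degree with last row $z_re_r$.

Apply (A.4) successively, with $s'=e_{j-1}$ at each stage. The columns fill out the upper unipotent group, and we obtain
$$(\mathcal D_{m_2}\cdots\mathcal D_{m_r}\varphi)(m_1)=W(t),\qquad t_r=z_r,\quad t_j=\theta z_jt_{j+1}.$$
Here $W$ is the global Whittaker function of $\Phi$ with respect to $\Psi$.

If instead $s'=0$ at stage $j$, the integral contains the constant term of $\Phi$ along the parabolic of type $(j-1,r-j+1)$. So it vanishes. Thus (A.2) applies at every stage.

Put $\mu_j=\deg m_j$ and $t^0=\mathrm{diag}(\theta^{r-1},\dots,\theta,1)$. The function $g\mapsto W(t^0g)$ is a Whittaker function for an everywhere unramified character. By (N), $W(t^0)\ne0$ and
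$$(\mathcal D_{m_2}\cdots\mathcal D_{m_r}\varphi)(m_1)=W(t^0)\,q^{-\frac12\sum_jj(r-j)\mu_j}A(m),\qquad A(m)=\prod_xs_{\nu(x)}(\alpha_x). \tag{A.5}$$
The partition $\nu(x)$ has at most $r$ parts, and $\nu(x)_j-\nu(x)_{j+1}$ is the multiplicity of $x$ in $m_j$.

Formula (A.5) remains true when $m_r$ meets $N$. In that case both sides vanish, the right side because $\alpha_x$ has fewer than $r$ elements for $x\in N$. For $r=1$ there is no descent, and (A.5) is the multiplicativity of a Hecke character.

**Step 6. Function and weight.** By (A.1), the divisors that occur satisfy $\sum_jj\mu_j=D$. Put $b_0=\sum_{i=1}^{r-1}(d_i+i)$.

The exponent of $q$ accumulated by iterating (A.2) is
$$b_0-\sum_jj(j-1)\mu_j.$$
The exponent of $q$ in the square of (A.5) is
$$-\sum_jj(r-j)\mu_j=-(r-1)D+\sum_jj(j-1)\mu_j.$$
Their sum does not depend on $m$. Normalize $\Phi$ so that
$$q^{(b_0-(r-1)D)/2}\,W(t^0)=1.$$
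Then (A.3) and (A.5) give
$$(T^*\varphi)(h)=A(h,0,\dots,0)=\Lambda(h).$$
This is property 1.

In the same way, (A.2) gives
$$\|\varphi\|^2=\sum_{\sum_jj\mu_j=D}|A(m)|^2.$$
By the Cauchy identity for Schur polynomials, this is the coefficient of $Z^D$ in
$$\prod_x\ \prod_{\alpha,\alpha'\in\alpha_x}\big(1-\alpha\overline{\alpha'}Z^{\deg x}\big)^{-1}=\exp\Big(\sum_{l\ge1}S_l\frac{Z^l}l\Big).$$
The coefficient is a polynomial in $S_1,\dots,S_D$ with non-negative coefficients. It equals $q^D$ when $S_l=q^l$ for all $l$. By Lemma 1.2 it is therefore $q^D(1+O(q^{-1/2}))$. This is property 2. ∎

### A.2 Proof of Lemma 3.2

Use the standard model $\bigoplus_i\mathcal O(a_i)$ for each bundle. Encode $f\in\mathcal H_j$ by the vector
$$\sum_E|\mathrm{Aut}\,E|^{-1/2}\sum_sf(E,s)\,|E,s\rangle.$$
At level $1$, this replaces a divisor by the uniform superposition of its $q-1$ defining forms. The map $f\mapsto\widehat f$ is a Fourier transform over $k$ in each coordinate. It remains to pass from $(E,\xi)$ to $(E_\xi,s_\xi)$.

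Let $\mathcal Z$ be the set of exact sequences
$$z:\quad0\longrightarrow\mathcal O\xrightarrow{\ s\ }E^+\xrightarrow{\ p\ }E(2)\longrightarrow0,$$
where $E$ and $E^+$ are standard models of levels $j$ and $j+1$. Put $\alpha(z)=(E,\xi)$, where $\xi$ is the class of $z$, and put $\beta(z)=(E^+,s)$.

The fibres of $\alpha$ are torsors under $\mathrm{Aut}\,E^+$, because $\mathrm{Hom}(E(2),\mathcal O)=0$. The non-empty fibres of $\beta$ are torsors under $\mathrm{Aut}\,E$.

Let $I_\alpha$ and $I_\beta$ be the isometries that send a point of the image of $\alpha$, or of $\beta$, to the uniform superposition over its fibre. Applying $I_\alpha$ to the encoding of $\widehat f$ gives
$$\sum_{z\in\mathcal Z}\big(|\mathrm{Aut}\,E|\,|\mathrm{Aut}\,E^+|\big)^{-1/2}\,\widehat f(\alpha(z))\,|z\rangle.$$
Applying $I_\beta$ to the encoding of $T_jf$ gives the same vector. So it suffices to implement $I_\alpha$ and $I_\beta$, and to run the second circuit backwards.

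Each of them is implemented in four operations.

1. Compute a base point $z_0$ of the fibre. For $\alpha$, this is a Birkhoff factorization of the explicit transition matrix of $E_\xi$, obtained by row reduction. For $\beta$, it is the computation of a minimal basis of the kernel of $s^\vee:(E^+)^\vee\to\mathcal O$.
2. Prepare the uniform superposition over the acting automorphism group. As a set, this group is a product of groups $\mathrm{GL}_a(k)$ and a vector space, and it can be indexed efficiently row by row.
3. Compute $z=\gamma z_0$, where $\gamma$ is the group element.
4. Erase $\gamma$, $z_0$ and the input, by recomputing them from $z$.

All the classical computations are linear algebra over $k$, of size bounded in terms of $r$ and $n$. They can be done reversibly in time $(\log q)^{O(1)}$. ∎
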